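\documentclass[10pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\cost}{cost}

\title{On treeability of finite index extensions of Borel equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{3}

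\begin{abstract}
We prove that a countable Borel equivalence relation is treeable whenever it has a treeable subrelation of finite index. This answers a question of Jackson, Kechris and Louveau. The result is obtained by averaging, from a Borel counterpart of the Stallings--Swan theorem: a countable Borel equivalence relation is treeable if and only if it has cohomological dimension at most one, and the ring of coefficients does not matter. No measure and no finite generation are assumed. We also show that treeability descends along isometric extensions when the treeing is open in the fibers, and that strong treeability of groups is a commensurability invariant.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Treeability}

A countable Borel equivalence relation is \emph{treeable} if its classes are the connected components of an acyclic Borel graph. Among equivalence relations, these play the role of free groups. They were introduced by Adams~\cite{Ad}, and Adams and Spatzier~\cite{AS} showed that free probability preserving actions of infinite Kazhdan groups are never treeable. Ten years later Gaboriau~\cite{Ga00} proved that a treeing always realizes the cost, which distinguishes the free groups of different ranks up to orbit equivalence.

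The Borel theory was developed in 2002 by Jackson, Kechris and Louveau~\cite{JKL}. They showed that treeability passes to subrelations and to restrictions, and that free actions of finitely generated virtually free groups are treeable. Let us say that $E\subset F$ has \emph{finite index} if each $F$-class is a union of finitely many $E$-classes. If such an $E$ is hyperfinite then so is $F$~\cite{JKL}. The corresponding question for treeability was left open in~\cite[Section~6]{JKL}, see also~\cite{Ke24}:
\begin{equation}\label{problem}
\text{if $E$ is treeable and has finite index in $F$, is $F$ treeable?}
\end{equation}
To our knowledge, the answer was unknown even for index two, and even if one may discard a null set for an invariant probability measure.

\subsection{Cohomological dimension one}

For groups, the analogous problem goes back to Serre~\cite{Se}: is a torsion-free group with a free subgroup of finite index itself free? It was solved by showing that groups of cohomological dimension one are free. This is due to Stallings~\cite{St} in the finitely generated case and to Swan~\cite{Sw} in general. Dunwoody~\cite{Du} treated arbitrary rings of coefficients, see also~\cite{DD}. In these proofs a tree is built from cuts of a Cayley graph which have finite boundary. Niblo~\cite{Ni} later proved Stallings' theorem on ends by means of Sageev's cube complexes~\cite{Sa}.

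Several parts of this theory have been carried over to equivalence relations. Ghys~\cite{Gh} proved a version of the theorem on ends in the presence of a measure, and Tserunyan~\cite{Ts} obtained Borel free decompositions from colorings of finite cuts. Two recent works are the closest to ours. Chen, Poulin, Tao and Tserunyan~\cite{CPTT} showed that Borel median graphs with finite hyperplanes generate treeable relations. They deduced the same for locally finite Borel graphs whose components are quasi-isometric to trees or have bounded tree-width. Ishikura~\cite{Is} proved that a Borel graph of bounded degree which has cohomological dimension one, in a sense depending on the graph metric, is Lipschitz equivalent to an acyclic Borel graph.

These results start from one graph which generates the relation and has many cuts with finite boundary. The hypothesis of~\eqref{problem} does not supply such a graph. Once we add to a treeing of $E$ the edges needed to join different $E$-classes, the boundary of a cut coming from the treeing may become infinite.

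\subsection{Motivation and results}

\subsubsection{Finite index extensions}

Our approach has a parallel in the work of Ku\l aga-Przymus~\cite{KP}, who compared a flow $(T_t)_{t\in\R}$ with its time-one map, and an automorphism with its powers. A self-joining $\eta$ of the subaction is turned there into a self-joining of the whole action by averaging over the quotient:
\[
\eta\mapsto\int_0^1\eta\circ(T_t\times T_t)\,dt .
\]
An average of graph joinings need not be a graph joining, and 2-fold simplicity does not pass from $T_1$ to the flow. On the other hand, 2-fold quasi-simplicity does pass, because isometric extensions have a characterization which withstands averaging.

Our situation is similar. Each $E$-class inside an $F$-class carries a tree. In general none of these finitely many trees can be singled out in a Borel way, but we can take their average. It is no longer a tree, so we need a characterization of treeability which withstands averaging. The outcome is a positive answer to~\eqref{problem}:

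\begin{theorem}\label{thmA}
Let $E\subset F$ be countable Borel equivalence relations on a standard Borel space, such that each $F$-class contains finitely many $E$-classes. Then $F$ is treeable if and only if $E$ is treeable.
\end{theorem}

The index need not be bounded. The versions modulo null or meager sets follow by restricting both relations to a suitable Borel set.

\subsubsection{A linear criterion}

An \emph{additive bicombing} of $F$ assigns to each pair $(x,y)\in F$, in a Borel way, a finitely supported $1$-chain $\theta(x,y)$ on the class of $x$, so that
\[
\partial\theta(x,y)=y-x\quad\text{and}\quad\theta(x,y)+\theta(y,z)=\theta(x,z).
\]
The paths in a treeing give an example. Both conditions are preserved under finite averages. The existence of $\theta$ is the analog of projectivity of the augmentation ideal of a group, i.e.\ of cohomological dimension at most one. Precise definitions are in Section~\ref{se:bicombings}.

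\begin{theorem}\label{thmB}
For a countable Borel equivalence relation $F$ the following are equivalent:
\begin{enumerate}[(i)]
\item $F$ is treeable;
\item $H^2(F,\mathcal A)=0$ for every $F$-module $\mathcal A$;
\item $F$ has an additive bicombing over $\Z$;
\item $F$ has an additive bicombing over some standard Borel ring, for example over $\Q$, $\R$ or a finite field.
\end{enumerate}
\end{theorem}

The substance of this theorem is the implication from (iv) to (i), proved in Section~\ref{se:main}. The coefficients of $\theta$ define a family of cuts of each class. We exhaust $F$ by graphs $G_n$ which are so sparse that each of these cuts has finite boundary in every $G_n$. An increasing union of treeable relations need not be treeable, so it is not enough to find a treeing for each $G_n$. We use instead the smaller relations
\[
\{(x,y)\in F\colon \theta(x,y)\text{ is supported on }G_n\}.
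\]
They still exhaust $F$, and each of them is determined by a subfamily of our cuts. After an enlargement of the space, this allows us to extend a treeing from each stage to the next one.

Several ingredients are borrowed. The ambient space is an almost equality class of functions, as in~\cite{DD}, and the passage to median closures is a form of Sageev's construction. Projectivity was already used by Swan to go beyond finite generation. Nested families of cuts were obtained from Borel colorings in~\cite{Ts}. The construction of a spanning tree one color at a time (Proposition~\ref{pr:extend}) is adapted from~\cite{CPTT}. What we add is the exhaustion just described, and the way in which the consecutive treeings are fitted together.

\subsubsection{Isometric extensions, groups and cost}

With real coefficients we can also average over compact fibers. Let $K$ be a compact metrizable group with a closed subgroup $K_0$. Let $F$ be a relation on $X$ and let $\varphi\colon F\to K$ be a Borel cocycle, i.e.\ $\varphi(x,z)=\varphi(y,z)\varphi(x,y)$. The \emph{isometric extension} $F_\varphi$ is the relation on $X\times K/K_0$ in which $(x,s)$ is equivalent to the points $(y,\varphi(x,y)s)$, $(x,y)\in F$. We call a treeing $T$ of $F_\varphi$ \emph{open in the fibers} if for each $(x,y)\in F$ the set
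\begin{equation}\label{eq:open}
O(x,y):=\{s\in K/K_0\colon (x,s)\text{ and }(y,\varphi(x,y)s)\text{ are adjacent in }T\}
\end{equation}
is open. For finite $K/K_0$ this is no restriction.

\begin{theorem}\label{thmC}
If an isometric extension of $F$ has a treeing which is open in the fibers then $F$ is treeable.
\end{theorem}

A countable group is \emph{strongly treeable} if all its free probability preserving actions are treeable modulo null sets; many examples are given in~\cite{CGMT}. In Section~\ref{se:groups} we deduce that this property is a commensurability invariant. We also obtain the Schreier index formula for cost under the sole assumption that the smaller relation is treeable. This can be contrasted with the group constructed in the recent preprint~\cite{OA}. Its Bernoulli action has cost bounded away from one, while the costs of its ``finite height'' extensions tend to one.

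\subsubsection{Counter-examples}

Section~\ref{se:examples} describes the limits of these results. In Theorem~\ref{thmA}, the treeing of $F$ cannot be required to contain a treeing of $E$, and a finite quotient cannot be replaced with an amenable one. In Theorem~\ref{thmB}, finitely supported chains cannot be replaced with square-summable ones.

\section{Preliminaries}

We put $\N=\{0,1,2,\dots\}$. Throughout, $F$ is a Borel equivalence relation with countable classes on a standard Borel space $X$, and $[x]$ is the class of $x$. We fix a Borel linear order on $X$. For a standard Borel space $W$, we denote by $\Fin(W)$ the standard Borel space of its finite subsets.

\subsection{Borel selections and colorings}

By the Lusin--Novikov theorem~\cite[Theorem~18.10]{Ke95}, a Borel subset of a product of standard Borel spaces which has countable sections is a countable union of graphs of Borel partial functions. The following consequences will be used without further comment. Quantification over such sections preserves Borelness, and a point can be chosen from each non-empty section in a Borel way. Countable-to-one Borel maps send Borel sets to Borel sets.

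By the Feldman--Moore theorem~\cite{FM}, there are Borel automorphisms $\gamma_0,\gamma_1,\dots$ of $X$ such that
\begin{equation}\label{eq:FM}
[x]=\{\gamma_jx\colon j\in\N\}\quad\text{for all }x\in X.
\end{equation}
We fix such a sequence. The next lemma is a variant of standard facts from~\cite{KST,KM}.

\begin{lemma}\label{lm:color}
Let $Z,W$ be standard Borel spaces and let $A\colon Z\to\Fin(W)$ be Borel. Suppose that each $w\in W$ belongs to $A(z)$ for only countably many $z$. Then there exists a Borel map $\kappa\colon Z\to\N$ such that $A(z)\cap A(z')=\varnothing$ whenever $z\neq z'$ and $\kappa(z)=\kappa(z')$.
\end{lemma}

\begin{proof}
There is a Borel function $\iota(w,z)\in\N$, defined for $w\in A(z)$, which is injective in $z$ for each $w$. Put $\rho(z):=\max\{\iota(w,z)\colon w\in A(z)\}$, where $\max\varnothing=0$. Call distinct points $z,z'$ neighbors if $\rho(z)=\rho(z')$ and $A(z)\cap A(z')\neq\varnothing$. A point $z$ has at most $(\rho(z)+1)\cdot\#A(z)$ neighbors.

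Let $(N_i)_{i\in\N}$ be a basis of a compatible Polish topology on $Z$. Let $\rho'(z)$ be the least $i$ such that $N_i$ contains $z$ and none of its neighbors. Then $\rho'$ is Borel and takes different values at neighbors. It remains to code the pair $(\rho,\rho')$ by one natural number.
\end{proof}

\subsection{Treeings}

A \emph{treeing} of $F$ is an acyclic Borel graph on $X$ whose components are the $F$-classes. It need not be locally finite.

\begin{proposition}[{\cite[Proposition~3.3]{JKL}}]\label{pr:JKL}
If $F$ is treeable then so is every Borel subrelation of $F$, and so is the restriction $F|_Y$ to every Borel set $Y\subset X$.
\end{proposition}

\begin{remark}\label{rm:union}
Let $F_0\subset F_1\subset\dots$ be countable Borel equivalence relations on Borel sets $Y_0\subset Y_1\subset\dots$, with treeings $S_0\subset S_1\subset\dots$. Since a cycle has finitely many edges, $\bigcup_nS_n$ is a treeing of $\bigcup_nF_n$.
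\end{remark}

\subsection{Bicombings and cohomology}\label{se:bicombings}

A \emph{standard Borel ring} is a ring $\Bbbk$ with $1\neq0$, whose underlying set is a standard Borel space and whose operations are Borel. Let $C$ be an $F$-class. A \emph{$0$-chain} on $C$ is a finite formal $\Bbbk$-linear combination of points of $C$. A \emph{$1$-chain} is such a combination of ordered pairs $e=(e^-,e^+)\in C^2$. The boundary map is linear and given by $\partial e=e^+-e^-$.

\begin{definition}
An \emph{additive bicombing} of $F$ over $\Bbbk$ is a family of $1$-chains
\[
\theta(x,y)=\sum_{e\in[x]^2}\theta_e(x,y)\,e,\qquad (x,y)\in F,
\]
such that the map $(x,y,e)\mapsto\theta_e(x,y)$ is Borel and, for all equivalent $x,y,z$,
\begin{align}
\partial\theta(x,y)&=y-x,\label{eq:bd}\\
\theta(x,y)+\theta(y,z)&=\theta(x,z).\label{eq:add}
\end{align}
\end{definition}

It follows from~\eqref{eq:add} that $\theta(x,x)=0$ and $\theta(y,x)=-\theta(x,y)$.

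\begin{remark}\label{rm:tree}
Let $T$ be a tree whose vertices lie in one $F$-class. Orient each edge from its smaller end to the larger one. For vertices $x,y$ let $\theta^T(x,y)$ be the sum of the edges of the simple path from $x$ to $y$, with sign $+$ if the edge is traversed according to its orientation and with sign $-$ otherwise. Then~\eqref{eq:bd} and~\eqref{eq:add} hold. In particular, every treeing gives an additive bicombing over $\Z$.
\end{remark}

An \emph{$F$-module} is a standard Borel space $\mathcal A$ with a Borel map onto $X$, whose fibers $\mathcal A_x$ are countable abelian groups, together with isomorphisms $\mathcal A_x\to\mathcal A_y$ for $(x,y)\in F$ which are compatible with composition. The group operations and the isomorphisms are required to be jointly Borel. We use these isomorphisms to identify the fibers over one class. An \emph{$n$-cochain} is a Borel map which sends each tuple $(x_0,\dots,x_n)$ of equivalent points to an element of $\mathcal A_{x_0}$. The groups $H^n(F,\mathcal A)$ are defined by the coboundary
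\[
\delta c(x_0,\dots,x_{n+1})=\sum_{i=0}^{n+1}(-1)^ic(x_0,\dots,x_{i-1},x_{i+1},\dots,x_{n+1}).
\]
Cohomology will be needed only in Appendix~\ref{app}.

\subsection{Cuts and medians -- tools}

Two sets $H,H'$ are \emph{nested on} a set $L$ if at least one of the sets
\[
H\cap H',\quad H\cap H'^c,\quad H^c\cap H',\quad H^c\cap H'^c
\]
is disjoint from $L$. This property passes to subsets of $L$. It is unchanged if $H$ or $H'$ is replaced with its complement. The three lemmas below are elementary, and versions of them are well known.

\begin{lemma}\label{lm:cuts}
Let $P$ be the vertex set of a connected graph and let $H,H'\subset P$. Let $B,B'\subset P$ be disjoint sets, each of which is empty or spans a connected subgraph. Suppose that every edge between $H$ and $P\setminus H$ has both ends in $B$, and every edge between $H'$ and $P\setminus H'$ has both ends in $B'$. Then $H$ and $H'$ are nested on $P$.
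\end{lemma}

\begin{proof}
No edge with both ends in $B$ joins $H'$ to its complement. Hence $B$ lies on one side of $H'$, and likewise $B'$ lies on one side of $H$. Passing to complements, we may assume that $B\cap H'=B'\cap H=\varnothing$. Then $H\cap H'$ is disjoint from $B\cup B'$, so no edge leaves $H\cap H'$. Thus either $H\cap H'=\varnothing$ or $H=H'=P$, and in both cases the sets are nested.
\end{proof}

Let $I$ be a countable set. For $v,w,z\in\N^I$ we denote by $\med(v,w,z)$ their coordinatewise median. A set is \emph{median closed} if it is closed under this operation, and the \emph{median closure} of $D$ is the smallest median closed set containing $D$. The \emph{half-spaces of coordinate} $e\in I$ are the sets $\{v\colon v(e)\leq a\}$, $a\in\N$, and their complements. For every half-space $H$,
\begin{equation}\label{eq:major}
\med(v,w,z)\in H\iff\text{at least two of $v,w,z$ belong to $H$}.
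\end{equation}

\begin{lemma}\label{lm:closure}
If two half-spaces are nested on $D\subset\N^I$ then they are nested on the median closure of $D$.
\end{lemma}

\begin{proof}
We may assume that the half-spaces $H,H'$ satisfy $H\cap H'\cap D=\varnothing$. If $\med(v,w,z)\in H\cap H'$ then, by~\eqref{eq:major}, one of $v,w,z$ belongs to $H\cap H'$. So the complement of $H\cap H'$ is a median closed set containing $D$.
\end{proof}

Let $L\subset\N^I$ and $J\subset I$. A \emph{$J$-block} of $L$ is a class of the relation $v|_J=w|_J$ on $L$. A \emph{$J$-wall} is an unordered partition of $L$ into two non-empty sets $L\cap H$ and $L\setminus H$, where $H$ is a half-space with coordinate in $J$.\footnote{Half-spaces which induce the same partition of $L$ define the same wall.} Two $J$-blocks are \emph{adjacent} if exactly one $J$-wall separates them.

\begin{lemma}\label{lm:blocks}
Let $L\subset\N^I$ be a non-empty median closed set, any two elements of which differ in finitely many coordinates. Suppose that any two half-spaces with coordinates in $J$ are nested on $L$. Then the adjacency graph on the $J$-blocks of $L$ is a tree.
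\end{lemma}

\begin{proof}
Let $d(v,w)$ be the number of $J$-walls separating $v,w\in L$. It is finite, and it vanishes exactly when $v,w$ lie in the same block.

Suppose that $d(v,w)\geq2$. Take two different walls separating $v$ and $w$, and let $H,H'\subset L$ be their sides containing $v$. Both $H\cap H'$ and $L\setminus(H\cup H')$ are non-empty, so by nestedness we may assume that $H\subsetneq H'$. Choose $z\in H'\setminus H$ and put $m:=\med(v,w,z)\in L$. By~\eqref{eq:major}, we have $m\in H'\setminus H$, and no wall separates $m$ from both $v$ and $w$. Hence
\[
d(v,w)=d(v,m)+d(m,w),
\]
and both summands are positive. By induction on $d(v,w)$, the graph is connected.

Label each edge with the wall separating its ends. We claim that different edges have different labels. Indeed, suppose that $d(v,w)=d(v',w')=1$, that both pairs are separated by the same wall, and that $v,v'$ lie on the same side of it. Any other wall separates $v$ from $v'$ if and only if it separates $w$ from $w'$. If it did so, the points $v,w,v',w'$ would occupy all four intersections of the sides of the two walls, contrary to nestedness. Thus $d(v,v')=d(w,w')=0$, which proves the claim. A cycle crosses each wall an even number of times, so there are no cycles.
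\end{proof}

\section{From bicombings to treeings}\label{se:main}

The aim of this section is to prove the following:

\begin{proposition}\label{pr:main}
If $F$ has an additive bicombing over a standard Borel ring then $F$ is treeable.
\end{proposition}

We fix such a bicombing $\theta$ for the whole section.

\subsection{Coordinates}

Let $C$ be an $F$-class and let $e\in C^2$. By~\eqref{eq:add}, the condition $\theta_e(x,y)=0$ defines an equivalence relation on $C$. We label its classes using~\eqref{eq:FM}: for $x\in C$ put
\[
\widehat x(e):=\min\{j\in\N\colon\theta_e(x,\gamma_je^-)=0\}.
\]
In this way each $x\in C$ gives a point $\widehat x\in\N^{C^2}$, and
\begin{equation}\label{eq:coord}
\widehat x(e)\neq\widehat y(e)\iff e\in\supp\theta(x,y).
\end{equation}
In particular, $\widehat x$ and $\widehat y$ differ in finitely many coordinates. Let $V_C$ be the set of all $v\in\N^{C^2}$ which differ in finitely many coordinates from $\widehat x$ for some (equivalently, every) $x\in C$. It is countable and median closed. Let $V$ be the disjoint union of the sets $V_C$, and let $\widetilde F$ be the equivalence relation on $V$ whose classes are these sets.

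\begin{lemma}\label{lm:V}
There is a standard Borel structure on $V$ for which the relation $\widetilde F$, the evaluation $(v,e)\mapsto v(e)$ and the median of equivalent triples are Borel. Moreover, $x\mapsto\widehat x$ is a Borel injection.
\end{lemma}

\begin{proof}
We will attach to each $v\in V_C$ a point of $C$, with no choices involved. For $x\in C$ consider the $0$-chain
\begin{equation}\label{eq:bary}
b_x(v):=x+\sum_{e\in C^2}\theta_e(x,\gamma_{v(e)}e^-)\,\partial e.
\end{equation}
The sum is finite, since the terms with $v(e)=\widehat x(e)$ vanish. By~\eqref{eq:add} and~\eqref{eq:bd},
\[
b_x(v)-b_y(v)=x-y+\sum_{e\in C^2}\theta_e(x,y)\,\partial e=0.
\]
Thus $b(v):=b_x(v)$ does not depend on $x$. Its coefficients add up to $1\neq0$, so its support is a non-empty finite subset of $C$. Let $\pi(v)$ be the least element of this support. We have $b(\widehat x)=x$, whence $\pi(\widehat x)=x$.

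Call a pair $(x,\tau)$ a code if $x\in X$ and $\tau$ is a function from a finite subset of $[x]^2$ to $\N$, such that $\tau(e)\neq\widehat x(e)$ on the domain of $\tau$. The codes form a Borel subset of $X\times\Fin(F\times\N)$. A code represents the element $v\in V_{[x]}$ which equals $\tau$ on the domain of $\tau$ and equals $\widehat x$ elsewhere. Given $v\in V_C$ and $x\in C$, exactly one code with first entry $x$ represents $v$. By~\eqref{eq:bary}, $\pi(v)$ is a Borel function of the code. Hence the codes for which $x=\pi(v)$ form a Borel set, and this set is in bijection with $V$. We use it to define the Borel structure on $V$.

Now $\pi$ and the evaluation are Borel, and so is $\widetilde F=(\pi\times\pi)^{-1}F$. The point $\widehat x$ corresponds to the code $(x,\varnothing)$. Finally, the graph of the median is defined from the evaluation by a quantifier over $e\in C^2$, so it is Borel.
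\end{proof}

From now on we identify $x$ with $\widehat x$. Thus $X$ is a Borel subset of $V$ and $F=\widetilde F|_X$. For a Borel set $U\subset F$ let
\[
R_U:=\{(v,w)\in\widetilde F\colon v(e)=w(e)\text{ for all coordinates }e\notin U\}.
\]
This is a Borel equivalence relation on $V$ with median closed classes. Notice that $R_\varnothing$ is the equality and $R_F=\widetilde F$. Since equivalent points differ in finitely many coordinates,
\begin{equation}\label{eq:cont}
R_U=\bigcup_jR_{U_j}\quad\text{whenever }U_0\subset U_1\subset\dots\text{ and }U=\bigcup_jU_j.
\end{equation}

\subsection{Exhaustion by sparse graphs}

Apply Lemma~\ref{lm:color} with $Z=W=F$ and $A(x,y)=\supp\theta(x,y)$. Its hypothesis holds because the $F$-classes are countable. For the resulting map $\kappa\colon F\to\N$ put
\[
G_n:=\{f\in F\colon\kappa(f)<n\}\quad\text{and}\quad R_n:=R_{G_n},\qquad n\in\N.
\]
Then $\varnothing=G_0\subset G_1\subset\dots$ and $\bigcup_nG_n=F$. Moreover,
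\begin{equation}\label{eq:sparse}
\text{each $e\in F$ belongs to $\supp\theta(x,y)$ for at most $n$ pairs $(x,y)\in G_n$.}
\end{equation}
The set $G_n$ has two roles. In the definition of $R_n$ it is a set of coordinates. We also regard it as a graph on $X$, by forgetting orientations and loops. These roles are linked as follows.

\begin{lemma}\label{lm:connected}
Each class of $R_n|_X$ is contained in one connected component of $G_n$.
\end{lemma}

\begin{proof}
Let $x,y\in X$ be $R_n$-equivalent. By~\eqref{eq:coord}, $\supp\theta(x,y)\subset G_n$. Let $P$ be the component of $x$. For each $e\in G_n$, the coefficients of $\partial e$ at the points of $P$ add up to zero. So the same holds for $\partial\theta(x,y)=y-x$. Since $1\neq0$, we get $y\in P$.
\end{proof}

Let $M_n\subset V$ be the union of the median closures of all classes of $R_n|_X$. It is obtained from $X$ in countably many steps, each of which adds the medians of all $R_n$-equivalent triples. The median is countable-to-one, so $M_n$ is Borel. We have
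\[
X=M_0\subset M_1\subset M_2\subset\dots.
\]
Since the $R_n$-classes are median closed, each class of $R_n|_{M_n}$ is the median closure of one class of $R_n|_X$.

\begin{lemma}\label{lm:nested}
For every $n\in\N$ there exists a Borel map $\chi_n\colon F\to\N$ with the following property. Let $C$ be an $F$-class, let $L\subset V_C$ be a class of $R_n|_{M_n}$, and let $e,e'\in C^2$ satisfy $\chi_n(e)=\chi_n(e')$. Then any two half-spaces of coordinates $e$ and $e'$ are nested on $L$.
\end{lemma}

\begin{proof}
For $e\in F$ consider the finite sets $B\subset[e^-]$ such that:
\begin{enumerate}[(a)]
\item $x,y\in B$ whenever $(x,y)\in G_n$ and $e\in\supp\theta(x,y)$;
\item any two points of $B$ which lie in the same component of $G_n$ are joined by a $G_n$-path inside $B$.
\end{enumerate}
Such sets exist. Indeed, by~\eqref{eq:sparse} condition (a) involves finitely many points, and we can add a path between any two of them which lie in the same component. There are countably many candidates for $B$, so we can choose one, say $B(e)$, as a Borel function of $e$. Let $\chi_n$ be given by Lemma~\ref{lm:color} applied to the map $B\colon F\to\Fin(X)$.

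Let $L,e,e'$ be as in the statement, and let $H,H'$ be half-spaces of coordinates $e,e'$. If $e=e'$ then they are nested because $\N$ is linearly ordered. Suppose that $e\neq e'$, so that $B(e)\cap B(e')=\varnothing$. By Lemma~\ref{lm:connected}, $L\cap X$ is contained in a component $P$ of $G_n$. By~\eqref{eq:coord} and (a), each edge of $G_n$ between $P\cap H$ and $P\setminus H$ has both ends in $B(e)\cap P$. By (b), this set is empty or connected. The same holds for $H'$ and $B(e')\cap P$. Lemma~\ref{lm:cuts} shows that $H$ and $H'$ are nested on $P$, hence on $L\cap X$. By Lemma~\ref{lm:closure}, they are nested on $L$.
\end{proof}

\begin{remark}
The colorings $\chi_n$ for different $n$ are unrelated. Half-spaces which are nested at one stage may cease to be nested at the next one. Only the treeings will be made compatible.
\end{remark}

\subsection{Extending treeings}

\begin{proposition}\label{pr:extend}
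Let $n\in\N$ and let $U\subset U'\subset G_n$ be Borel. Then every treeing of $R_U|_{M_n}$ is contained in a treeing of $R_{U'}|_{M_n}$. In particular, taking $U=\varnothing$, the relation $R_{U'}|_{M_n}$ is treeable.
\end{proposition}

\begin{proof}
Let $S$ be a treeing of $R_U|_{M_n}$. Assume first that $\chi_n$ is constant on $U'\setminus U$.

Let $L\subset V_C$ be a class of $R_{U'}|_{M_n}$ and put $J:=(U'\setminus U)\cap C^2$. The set $L$ is the intersection of an $R_{U'}$-class with a class of $R_n|_{M_n}$. So it is median closed and, by Lemma~\ref{lm:nested}, any two half-spaces with coordinates in $J$ are nested on it. The $J$-blocks of $L$ are exactly the classes of $R_U|_{M_n}$ contained in $L$. Each of them is spanned by a component of $S$, and by Lemma~\ref{lm:blocks} their adjacency graph is a tree. Therefore we obtain a tree on $L$ if we add to $S$ exactly one edge between any two adjacent blocks.

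It remains to select these edges in a Borel way. The set of pairs $(v,w)\in R_{U'}|_{M_n}$ which lie in adjacent blocks is Borel, since its definition involves only quantifiers over countable classes and over $\N$. For such a pair the set
\[
\{e\in J\colon v(e)\neq w(e)\}
\]
is finite and non-empty. It depends only on the unordered pair of blocks, as the coordinates in $J$ are constant on blocks. Let $u\in X$ be the least of the points $e^-$, where $e$ runs over this set. Fix Borel automorphisms $\widetilde\gamma_0,\widetilde\gamma_1,\dots$ of $V$ which enumerate the $\widetilde F$-classes as in~\eqref{eq:FM}. In each of the two blocks take the first point of the sequence $\widetilde\gamma_0u,\widetilde\gamma_1u,\dots$ which belongs to it, and join these two points. This edge is a Borel function of $(v,w)$ and depends only on the unordered pair of blocks. Adding all such edges to $S$ gives the required treeing.

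In the general case put $U_j:=U\cup\{e\in U'\colon\chi_n(e)<j\}$ for $j\in\N$. Then $U_0=U$ and $\chi_n$ is constant on $U_{j+1}\setminus U_j$. The first part of the proof yields an increasing sequence of treeings of the relations $R_{U_j}|_{M_n}$, starting with $S$. By~\eqref{eq:cont} and Remark~\ref{rm:union}, their union is a treeing of $R_{U'}|_{M_n}$.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Proposition~\ref{pr:main}]
We construct treeings $S_n$ of $R_n|_{M_n}$ such that $S_0\subset S_1\subset\dots$. Since $R_0$ is the equality, we take $S_0=\varnothing$. Suppose that $S_n$ is given.

First we enlarge the space, i.e.\ we extend $S_n$ to a treeing $S_n'$ of $R_n|_{M_{n+1}}$. Let $Y$ be the Borel set of those points of $M_{n+1}$ which are $R_n$-equivalent to a point of $M_n$. There are two kinds of classes of $R_n|_{M_{n+1}}$.
\begin{enumerate}[(a)]
\item A class contained in $Y$ contains exactly one component of $S_n$. We join each $v\in Y\setminus M_n$ to one $R_n$-equivalent point of $M_n$, chosen in a Borel way. This attaches leaves to the trees of $S_n$ and gives a treeing of $R_n|_Y$.
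\item The remaining classes are disjoint from $M_n$, so they carry no edges of $S_n$. By Proposition~\ref{pr:extend} at stage $n+1$, with $U=\varnothing$ and $U'=G_n$, the relation $R_n|_{M_{n+1}}$ has a treeing. We use its restriction to the invariant set $M_{n+1}\setminus Y$.
\end{enumerate}
Let $S_n'$ be the union of the graphs from (a) and (b).

Next we enlarge the relation. By Proposition~\ref{pr:extend} at stage $n+1$, now with $U=G_n$ and $U'=G_{n+1}$, the treeing $S_n'$ extends to a treeing $S_{n+1}$ of $R_{n+1}|_{M_{n+1}}$.

Put $M:=\bigcup_nM_n$. By~\eqref{eq:cont}, we have $\bigcup_nR_n|_{M_n}=\widetilde F|_M$. This relation is treeable by Remark~\ref{rm:union}. Since $X\subset M$ and $F=\widetilde F|_X$, Proposition~\ref{pr:JKL} shows that $F$ is treeable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Condition (i) implies (iii) by Remark~\ref{rm:tree}, (iii) is a special case of (iv), and (iv) implies (i) by Proposition~\ref{pr:main}. The equivalence of (ii) and (iii) is formal, see Proposition~\ref{pr:cohom}.
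\end{proof}

\section{Treeability and averaging}

\subsection{Finite index extensions}

\begin{proof}[Proof of Theorem~\ref{thmA}]
If $F$ is treeable then so is $E$, by Proposition~\ref{pr:JKL}.

Conversely, let $T$ be a treeing of $E$ and let $\theta^T$ be as in Remark~\ref{rm:tree}. Consider an $F$-class $C$ and an $E$-class $D\subset C$. For $x\in C$ let $p_D(x)$ be the first point of the sequence $\gamma_0x,\gamma_1x,\dots$ which belongs to $D$. For $x,y\in C$ define the $1$-chain
\[
\theta^D(x,y):=(x,p_D(x))+\theta^T(p_D(x),p_D(y))-(y,p_D(y)).
\]
Its boundary is $y-x$. In the sum $\theta^D(x,y)+\theta^D(y,z)$ the two terms $(y,p_D(y))$ cancel, so $\theta^D$ satisfies~\eqref{eq:add}.

Let $D_1,\dots,D_k$ be all the $E$-classes in $C$ and put
\begin{equation}\label{eq:average}
\theta(x,y):=\frac1k\sum_{i=1}^k\theta^{D_i}(x,y).
\end{equation}
These chains have rational coefficients and finite supports, and they satisfy~\eqref{eq:bd} and~\eqref{eq:add}. They do not depend on the numbering of the classes. To compute $\theta(x,y)$ we may therefore number the classes in the order in which they are met by $\gamma_0x,\gamma_1x,\dots$, which shows that $\theta$ is Borel. Thus $F$ has an additive bicombing over $\Q$, and it is treeable by Proposition~\ref{pr:main}.
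\end{proof}

\subsection{Isometric extensions}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $T$ be a treeing of $F_\varphi$ which is open in the fibers, and let $\lambda$ be the $K$-invariant probability measure on $K/K_0$. The $F_\varphi$-class of $(x,s)$ projects bijectively onto $[x]$. So $T$ induces a tree $T_{x,s}$ on $[x]$, and
\begin{equation}\label{eq:equiv}
T_{y,\varphi(x,y)s}=T_{x,s}\quad\text{for }(x,y)\in F.
\end{equation}
We replace~\eqref{eq:average} with
\[
\theta(x,y):=\int_{K/K_0}\theta^{T_{x,s}}(x,y)\,d\lambda(s),
\]
where the integral is taken coefficientwise. The integrands are bounded and jointly Borel, so the coefficients of $\theta$ are Borel.

Fix $(x,y)\in F$ and a sequence of distinct points $x=x_0,x_1,\dots,x_m=y$ in $[x]$. In the notation of~\eqref{eq:open}, this sequence is a path in $T_{x,s}$ if and only if
\[
\varphi(x,x_i)s\in O(x_i,x_{i+1})\quad\text{for }0\leq i<m.
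\]
This defines an open set of parameters $s$. As the sequence varies, these sets partition the compact space $K/K_0$, so only finitely many of them are non-empty. Hence $\theta(x,y)$ is a finite convex combination of paths from $x$ to $y$. In particular, it has finite support and satisfies~\eqref{eq:bd}.

By~\eqref{eq:equiv} and the invariance of $\lambda$, we have $\theta(y,z)=\int\theta^{T_{x,s}}(y,z)\,d\lambda(s)$ for all $y,z\in[x]$. This gives~\eqref{eq:add}. So $\theta$ is an additive bicombing over $\R$, and Proposition~\ref{pr:main} applies.
\end{proof}

\subsection{Groups and cost}\label{se:groups}

\begin{corollary}
Let $\Lambda$ be a subgroup of finite index in a countable group $\Gamma$.
\begin{enumerate}[(i)]
\item For every Borel action of $\Gamma$, free or not, the orbit relation of $\Gamma$ is treeable if and only if the orbit relation of $\Lambda$ is treeable.
\item $\Gamma$ is strongly treeable if and only if $\Lambda$ is strongly treeable.
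\end{enumerate}
\end{corollary}

\begin{proof}
Each $\Gamma$-orbit consists of at most $[\Gamma:\Lambda]$ orbits of $\Lambda$, so (i) follows from Theorem~\ref{thmA}. Applying (i) on an invariant Borel set of full measure, we see that $\Gamma$ is strongly treeable whenever $\Lambda$ is. Conversely, a free probability preserving action of $\Lambda$ induces such an action of $\Gamma$. The orbit relation of the former is the restriction of the orbit relation of the latter to a set of positive measure, and we use Proposition~\ref{pr:JKL}.
\end{proof}

\begin{corollary}
Suppose that $F$ preserves a probability measure, that $E\subset F$ is treeable, and that each $F$-class contains exactly $k<\infty$ classes of $E$. Then
\[
\cost(E)-1=k\,(\cost(F)-1).
\]
\end{corollary}

\begin{proof}
Gaboriau~\cite{Ga02} showed that the $\ell^2$-Betti numbers satisfy $\beta_n(E)=k\beta_n(F)$, and that $\cost-1=\beta_1-\beta_0$ for every treeable relation. By Theorem~\ref{thmA}, the second formula applies to $F$ as well as to $E$.
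\end{proof}

\section{Counter-examples}\label{se:examples}

The examples in this section are direct consequences of known results. We denote by $\mathbb F_r$ the free group of rank $r$.

\subsection{The treeing of $E$ has to be changed}

Let $F$ be the orbit relation of the free part of a non-trivial Bernoulli action of $\mathbb F_2$. Let $E$ be the orbit relation of a subgroup of index two, which is isomorphic to $\mathbb F_3$. By~\cite{Ga00}, every treeing of $F$ has cost $2$ and every treeing of $E$ has cost $3$. So no treeing of $F$ contains a treeing of $E$. Moreover, $E$ is ergodic, whence one cannot choose one $E$-class in each $F$-class in a Borel way. Thus the average~\eqref{eq:average} cannot be replaced with one of its terms.

Nor should one expect to find a treeing inside a prescribed generating graph. Bursics, Greb\'ik and Vidny\'anszky~\cite{BGV} showed that, for a suitable finite generating set of $\mathbb F_r$, the spanning subgraphs of the Schreier graph of the Bernoulli action do not even approximate the cost.

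\subsection{Amenable quotients}

Take a free probability preserving action of $\mathbb F_2\times\Z$. The orbit relation of the normal subgroup $\mathbb F_2$ is treeable, and the quotient group is $\Z$. The orbit relation of the whole group has cost one and is not hyperfinite, so it is not treeable~\cite{Ga00}. Hence Theorem~\ref{thmA} does not extend to amenable quotients.

\subsection{Chains with infinite support}

Let $\Gamma$ be an infinite Kazhdan group with a fixed finite generating set, and let $F$ be the orbit relation of a free probability preserving action of $\Gamma$. Regard $\partial$ as a bounded operator from square-summable $1$-chains on the Cayley graph to $\ell^2(\Gamma)$. Since $\Gamma$ is not amenable, the Laplacian $\partial\partial^*$ is invertible. So there is a square-summable chain $\xi$ whose boundary is the unit mass at the identity. Transport it to the orbit of $x$, to get a chain $\xi_x$ with $\partial\xi_x=x$. Then $\theta(x,y):=\xi_y-\xi_x$ is Borel and satisfies~\eqref{eq:bd} and~\eqref{eq:add}. However, $F$ is not treeable~\cite{AS}.

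This example has no summable version, since the coefficients of the boundary of a summable chain add up to zero. We do not know the answer to the following:

\begin{question}
Suppose that $F$ has a Borel family of real $1$-chains with absolutely summable coefficients, which satisfies~\eqref{eq:bd} and~\eqref{eq:add}. Is $F$ treeable?
\end{question}

\appendix

\section{Second cohomology}\label{app}

We include the formal part of Theorem~\ref{thmB}. A \emph{$1$-cycle} is a $1$-chain with zero boundary.

\begin{proposition}\label{pr:cohom}
$F$ has an additive bicombing over $\Z$ if and only if $H^2(F,\mathcal A)=0$ for every $F$-module $\mathcal A$.
\end{proposition}

\begin{proof}
For equivalent $x,y,z$ consider the $1$-cycle
\[
\Delta(x,y,z):=(y,z)-(x,z)+(x,y).
\]

Suppose that the second cohomology always vanishes. Let $\mathcal A_x$ be the countable group of integral $1$-cycles on $[x]$. These groups form an $F$-module, and $\Delta$ is a $2$-cocycle with values in it. Hence $\Delta=\delta g$ for some $1$-cochain $g$ with values in $\mathcal A$. Then $\theta(x,y):=(x,y)-g(x,y)$ satisfies~\eqref{eq:bd} and~\eqref{eq:add}.

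Conversely, let $\theta$ be an additive bicombing over $\Z$ and let $c$ be a $2$-cocycle with values in an $F$-module. For a point $o$ of a class $C$ and for $e\in C^2$ put $c_o(e):=c(o,e^-,e^+)$, and extend $c_o$ linearly to integral $1$-chains on $C$. The identity $\delta c=0$, evaluated at $(o,x,y,z)$ and at $(o,o',e^-,e^+)$, gives
\[
c(x,y,z)=c_o(\Delta(x,y,z))\quad\text{and}\quad c_{o'}(e)-c_o(e)=c(o,o',e^-)-c(o,o',e^+).
\]
By the second formula, the value of $c_o$ on a $1$-cycle does not depend on $o$. The chain $(x,y)-\theta(x,y)$ is a $1$-cycle, and we define a $1$-cochain by
\[
g(x,y):=c_x\big((x,y)-\theta(x,y)\big).
\]
Using~\eqref{eq:add}, we obtain $\delta g(x,y,z)=c_x(\Delta(x,y,z))=c(x,y,z)$.
\end{proof}

\begin{remark}
The first half of this proof works over any countable ring $\Bbbk$ with $1\neq0$. By Proposition~\ref{pr:main}, $F$ is therefore treeable as soon as $H^2(F,\mathcal A)=0$ for a single module, namely the module of $1$-cycles with coefficients in one such ring.
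\end{remark}

\end{document}
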